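\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}

\title[Non-squeezing and the weak topology]{Symplectic non-squeezing\\and the weak topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove non-squeezing for every $C^1$ symplectomorphism of Hilbert space that is weakly continuous together with its inverse, with no bound on its derivative. This includes the cubic NLS flow on the line. We also construct a symplectomorphism with all derivatives bounded that squeezes a ball into a thin cylinder, answering a question of Abbondandolo.
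\end{abstract}

\maketitle

\section{Introduction}

Killip, Visan, and Zhang \cite{KVZ1} proved that the flow of
\begin{equation}\label{nls}\tag{NLS}
iu_t+\Delta u=\pm|u|^pu,\qquad x\in\R^d,
\end{equation}
is non-squeezing on $L^2$ when $d=1$ and $p=2$. One step in their proof is well-posedness in the weak topology. We show that this step is enough by itself, for any symplectomorphism, whether or not it comes from a PDE.

Let $\HH$ be a separable infinite-dimensional complex Hilbert space, with real inner product $(u,v)=\Re\langle u,v\rangle$ and symplectic form $\omega(u,v)=(iu,v)$. A \emph{symplectomorphism} is a $C^1$ diffeomorphism of $\HH$ that preserves $\omega$. A map is \emph{weakly continuous} if it sends weakly convergent sequences to weakly convergent sequences. We write $e(X)$ for Hofer's displacement energy, recalled in Section~\ref{S:2}.

\begin{thm}[Weak continuity implies non-squeezing]\label{T:main}
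Let $\Phi$ be a symplectomorphism of $\HH$ such that $\Phi$ and $\Phi^{-1}$ are bounded on bounded sets. Let $\Pi\neq0$ be the orthogonal projection onto a finite-dimensional complex subspace, and suppose that $\Pi\Phi$ is weakly continuous. Then for all $z_*\in\HH$ and $R>0$,
\begin{equation}\label{E:energy}
e\bigl(\Pi\Phi(\bar B(z_*,R))\bigr)\geq\pi R^2.
\end{equation}
In particular, if $\|l\|=1$ and $z\mapsto\langle l,\Phi(z)\rangle$ is weakly continuous, then for every $\alpha\in\C$ there exists $z\in\bar B(z_*,R)$ with
\begin{equation}\label{E:cyl}
|\langle l,\Phi(z)\rangle-\alpha|\geq R.
\end{equation}
\end{thm}

If $\Phi$ and $\Phi^{-1}$ are both weakly continuous, then all the hypotheses hold for every $\Pi$. Thus Gromov's theorem \cite{Gromov} is valid for all such maps. The identity map shows that the constants are optimal.

Some hypothesis is needed. Abbondandolo \cite{Abb} recently constructed a smooth symplectomorphism, bounded on bounded sets together with its inverse, that squeezes a ball into a thinner cylinder. Its derivative is unbounded on that ball, and he asks whether non-squeezing holds when all derivatives are bounded on bounded sets. Our second result shows that it does not.

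\begin{thm}[Derivative bounds do not imply non-squeezing]\label{T:counter}
Let $0<r<R$ and let $\Pi$ be the orthogonal projection onto a closed complex subspace of infinite codimension. There is a smooth symplectomorphism $\Phi$ of $\HH$, equal to the identity outside a bounded set, such that all derivatives of $\Phi$ and $\Phi^{-1}$ are bounded and
$$
\|\Pi\Phi(z)\|<r\quad\text{for all }z\in\bar B(0,R).
$$
\end{thm}

Returning to \eqref{nls}, we obtain the following, which contains \cite[Theorem~1.1]{KVZ1}.

\begin{thm}[Non-squeezing for NLS]\label{T:nls}
Let $d\geq1$. Consider \eqref{nls} with $0<p<4/d$ and either sign, or with $p=4/d$ and the defocusing sign. For every $T\in\R$, the map $u(0)\mapsto u(T)$ on $L^2(\R^d)$ obeys \eqref{E:energy} and \eqref{E:cyl} for all $\Pi$ and $l$. When $p=4/d$, so do the wave operators and the scattering operator.
\end{thm}

The study of non-squeezing in infinite dimensions began with Kuksin \cite{Kuksin}, who treated compact perturbations of linear flows. Equations outside his framework were handled by approximations built for each model; see, for example, \cite{Bourgain,CKSTT,KVZ1,KVZ2,MSZ,Ntekoume}. Among abstract results, Abbondandolo and Majer \cite{AM} assume that the image of the ball is convex and that three derivatives are bounded. Sukhov and Tumanov \cite{ST} assume that $D\Phi$ and its inverse are uniformly bounded on a scale of compactly embedded Hilbert spaces. Cicmilovi\'c \cite{Cic} proved a further abstract theorem that recovers several of the PDE results. We have not been able to consult that thesis; as we recall it, it also imposes conditions on the derivative and it treats NLS. Moreover, \cite{KVZ1,KVZ2} remark that their methods extend to other dimensions and powers. We therefore claim no priority for \eqref{E:cyl} in the setting of Theorem~\ref{T:nls}. The contributions of this paper are Theorems~\ref{T:main} and~\ref{T:counter}.

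Weak continuity gives no uniform control on $D\Phi$. For example, act on the $k$th coordinate of $\ell^2$ by an area-preserving diffeomorphism supported in $\{|\zeta-1|<2^{-k}\}$ whose derivative exceeds $k$ somewhere. The resulting symplectomorphism is smooth and weakly continuous, as is its inverse, but its derivative is unbounded on $\bar B(0,2)$.

We do need $\Phi$ to be defined on all of $\HH$, unlike \cite{AM,ST}. We do not know whether non-squeezing holds for all weakly continuous symplectic diffeomorphisms from a ball onto an open set. This is why Theorem~\ref{T:nls} omits the focusing mass-critical equation.

We now describe the proofs. If \eqref{E:energy} fails, then a weakly continuous Hamiltonian of oscillation less than $\pi R^2$ displaces the ball. Its Galerkin truncations cannot displace the ball, by Hofer's inequality \cite{Hofer,HZ}. However, the trajectories that witness this need only converge weakly, and the Hamiltonian vector field need not respect weak limits. The key step, in Section~\ref{S:4}, is to find witnesses that start in one \emph{norm-compact} set. To do so, we penalize high modes at all scales simultaneously and average over the strengths of the penalties. The variational framework is that of Chaperon \cite{Chaperon} and Viterbo \cite{Viterbo}, and the averaging is a many-parameter form of Struwe's monotonicity trick \cite{Struwe}. We pass to the limit in Section~\ref{S:5}.

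Theorem~\ref{T:counter} is proved in Section~\ref{S:6}. From \cite{Abb} we take the picture of a hotel governed by control variables. Rather than visiting the rooms one at a time, we measure all their masses at once, which disturbs only the phases, and then select a comparatively empty combination of rooms. Brouwer's theorem forbids such a selection in finite dimensions. In infinite dimensions one can push the fixed point away along a ray, an idea from Lipschitz fixed point theory \cite{BS,LS}.

\section{Preliminaries}\label{S:2}

The Hamiltonian $h$ generates the equation $\dot z=i\nabla h(t,z)$. For a compact subset $X$ of a finite-dimensional complex Hilbert space $W$, the displacement energy $e(X)$ is the infimum of
$$
\|G\|_{\osc}:=\int_0^1\osc G(t,\cdot)\,dt,\qquad\osc:=\sup-\inf,
$$
over those $G\in C_c^\infty([0,1]\times W)$ whose time-one map carries $X$ to a set disjoint from $X$. A closed disk of radius $r$ in $\C$ has $e\leq\pi r^2$; see \cite[Chapter~5]{HZ}. In Theorem~\ref{T:main}, the set $\Pi\Phi(\bar B(z_*,R))$ is compact, by weak compactness of the ball. Hence \eqref{E:energy} implies \eqref{E:cyl}.

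We will use a standard minimax construction. Let $q$ be a nondegenerate quadratic form on a Euclidean space $E$, with negative and positive spectral subspaces $E_-$ and $E_+$. Let $\mathcal G$ be the space of bounded functions on $E$ whose gradient is bounded and uniformly continuous. For $g\in\mathcal G$, set
$$
c(g):=\inf_\sigma\,\sup_{v\in E_-}(q+g)(\sigma(v)),
$$
where $\sigma$ runs over continuous maps $E_-\to E$ with $\sigma(v)-v$ bounded. By Brouwer's theorem, the image of each $\sigma$ meets $E_+$. Thus $\inf g\leq c(g)\leq\sup g$. We write $\Crit(g)$ for the set of critical points of $q+g$. It is compact, since $|\nabla(q+g)|\to\infty$ at infinity.

\begin{lem}[Variation of the minimax value]\label{L:minimax}
Let $g,f\in\mathcal G$.
\begin{enumerate}
\item[(a)] $\inf f\leq c(g+f)-c(g)\leq\sup f$.
\item[(b)] If $f<\mu$ on $\Crit(g)$, then $\limsup_{s\downarrow0}s^{-1}[c(g+sf)-c(g)]\leq\mu$.
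\item[(c)] If $f=\mu$ on $\Crit(g+sf)$ for all $0\leq s\leq1$, then $c(g+f)=c(g)+\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate. For (b), put $F=q+g$. On the closed set $\{f\geq\mu\}$, the function $|\nabla F|$ has a positive lower bound. Hence for large $\lambda$, the bounded continuous vector field $Y=\lambda\nabla F/(1+|\nabla F|)$ obeys $(\nabla F,Y)\geq f-\mu$ everywhere. As $\nabla F$ is uniformly continuous,
$$
(F+sf)(v-sY(v))\leq F(v)+s\mu+o(s)\quad\text{uniformly in }v\in E.
$$
Replacing $\sigma$ by $\sigma-sY\circ\sigma$ proves (b). Finally, $s\mapsto c(g+sf)$ is Lipschitz by (a). In case (c), applying (b) to $\pm f$ shows that its derivative is $\mu$ almost everywhere.
\end{proof}

\section{Well-posedness in the weak topology for NLS}\label{S:3}

In this section we reduce Theorem~\ref{T:nls} to Theorem~\ref{T:main}. Let $I=(t_0,t_1)$ be an interval, assumed bounded if $p<4/d$. Write $F(u)=\pm|u|^pu$ and
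$$
X=L_t^qL_x^{p+2}(I\times\R^d),\qquad q=\tfrac{4(p+2)}{dp}>2.
$$
We denote by $X'$ the dual Lebesgue space and put
$$
\mathcal Sz=e^{it\Delta}z,\qquad\mathcal DG=-i\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds.
$$
By the Strichartz inequalities, $\mathcal S:L^2\to X$ and $\mathcal D:X'\to X\cap L^\infty_tL^2_x$ are bounded. By H\"older's inequality, $F:X\to X'$ is $C^1$ and
\begin{equation}\label{E:holder}
\|F'(u)v\|_{X'}\lesssim|I|^{1-dp/4}\|u\|_X^p\|v\|_X,
\end{equation}
where the power of $|I|$ is absent if $p=4/d$.

We use the following known facts. For each $z\in L^2$ there is a unique $u\in X$ with
\begin{equation}\label{E:duhamel}
u=\mathcal Sz+\mathcal DF(u).
\end{equation}
It obeys $\|u(t)\|_2=\|z\|_2$, and $\|u\|_X$ is bounded for $z$ in bounded sets. For $p<4/d$, see \cite{Tsutsumi,Cazenave}. For $p=4/d$, this follows from the local theory \cite{Cazenave} and Dodson's space-time bounds \cite{Dodson}. Define
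$$
\Phi(z):=\lim_{t\to t_1}e^{-it\Delta}u(t)=z-i\mathcal S^*F(u).
$$
Up to inversion and composition with $e^{\pm iT\Delta}$, each map in Theorem~\ref{T:nls} has this form. So it suffices to prove the following.

\begin{prop}
The map $\Phi$ is a symplectomorphism of $L^2(\R^d)$, and both $\Phi$ and $\Phi^{-1}$ are weakly continuous.
\end{prop}

\begin{proof}
Exchanging the roles of $t_0$ and $t_1$ yields $\Phi^{-1}$, so we need only consider $\Phi$. The operator $1-\mathcal DF'(u)$ is invertible on $X$, as one sees from \eqref{E:holder} by splitting $I$ into intervals on which $u$ is small. By the implicit function theorem, $z\mapsto u$ is $C^1$, and so is $\Phi$.

If $v_k=\mathcal Sz_k+\mathcal DG_k$ and $z_k^+=z_k-i\mathcal S^*G_k$ for $k=1,2$, then
$$
\omega(z_1^+,z_2^+)-\omega(z_1,z_2)=\int_I\bigl[(G_1,v_2)-(v_1,G_2)\bigr]\,dt.
$$
This follows by differentiation for test functions $G_k$, and by density for $G_k\in X'$. For solutions of the linearized equation, $G_k=F'(u)v_k$. The right side then vanishes because $F'(u)$ is pointwise a symmetric real-linear map. Thus $\Phi$ preserves $\omega$.

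Now let $z_n\rightharpoonup z$, with solutions $u_n$. As in \cite[\S4]{KVZ1}, we first show that $u_n$ is precompact in $L^2_{\rm loc}(I\times\R^d)$. For free solutions with bounded data, this follows from local smoothing \cite{CS} at high frequencies and the Arzel\`a--Ascoli theorem at low frequencies. Split a compact subinterval of $I$ into intervals $I_k$ of length at most $\tau$, with left endpoints $s_k$. As $q'\leq2$,
$$
\sum_k\|u_n-e^{i(t-s_k)\Delta}u_n(s_k)\|^2_{L^2_{t,x}(I_k\times\R^d)}
\lesssim\tau\sum_k\|F(u_n)\|_{X'(I_k)}^2\leq\tau\|F(u_n)\|_{X'}^2\lesssim\tau.
$$
Since $\tau$ is arbitrary, precompactness follows.

Along a subsequence, then, $u_n\to v$ almost everywhere. The spaces $X$ and $X'$ are reflexive, so boundedness gives $u_n\rightharpoonup v$ in $X$ and $F(u_n)\rightharpoonup F(v)$ in $X'$. Hence $v$ solves \eqref{E:duhamel}, and $\Phi(z_n)\rightharpoonup\Phi(z)$ along this subsequence. The same argument applies to every subsequence, which completes the proof.
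\end{proof}

\section{Finite-dimensional approximation}\label{S:4}

Let $\Phi$ and $\Pi$ be as in Theorem~\ref{T:main}. Precomposing with a translation, we may assume $z_*=0$; we write $B=\bar B(0,R)$. Fix a smooth compactly supported Hamiltonian $G$ on the range of $\Pi$ with $\|G\|_{\osc}<\pi R^2$. Let $\psi_t$ be the flow of $G(t,\Pi\,\cdot)$ on $\HH$ and put
$$
h(t,z):=G(t,\Pi\Phi(z)),\qquad\varphi_t:=\Phi^{-1}\circ\psi_t\circ\Phi.
$$
Then $\nabla h$ is continuous, and both $\varphi_t(z)$ and $\varphi_t^{-1}(z)$ are $C^1$ in $(t,z)$. Since $\Phi$ is symplectic, $\partial_t\varphi_t=i\nabla h(t,\varphi_t)$. By the boundedness hypothesis, there exists $A$ with
\begin{equation}\label{E:A}
\|\varphi_t(z)\|\leq A-1\quad\text{for }z\in B\text{ and }0\leq t\leq1.
\end{equation}

\subsection{Truncation and choice of scales}
Identify $\HH$ with $\ell^2$, and let $P_n$ be the projection onto the space $V_n$ spanned by the first $n$ coordinates. We need a spatial cutoff that commutes with every $P_n$. Take a smooth $\chi:\R\to[0,1]$ equal to $1$ on $[0,A^2]$ and to $0$ on $[4A^2,\infty)$, and define
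$$
\rho(z)_k:=\chi(\|P_kz\|^2)\,z_k.
$$
Then $\|\rho(z)\|\leq2A$ and $\rho P_n=P_n\rho$ everywhere, while $\rho(z)=z$ for $\|z\|\leq A$. Let $h_N(t,\cdot)$ be the restriction of $h(t,\rho(\cdot))$ to $V_N$. Each coordinate $\rho(z)_k$ is a smooth compactly supported function of $P_kz$. Hence $\nabla h_N$ is bounded and uniformly continuous on $[0,1]\times V_N$, with bounds that may depend on $N$. Moreover,
\begin{equation}\label{E:galerkin}
\nabla h_N(t,x)=P_N\nabla h(t,x)\quad\text{for }x\in V_N\text{ with }\|x\|<A.
\end{equation}

Choose $R_1<R$ with $\|G\|_{\osc}<\pi R_1^2$. Since $2\int_0^{2R_1}(R_1^2-s^2/4)^{1/2}\,ds=\pi R_1^2$, there exists $k\in C_c^\infty((0,2R_1))$ with $0\leq k(s)\leq(R_1^2-s^2/4)^{1/2}$ such that
$$
S(\xi):=\int_{\|\xi\|}^\infty k(s)\,ds\qquad\text{obeys}\qquad\|G\|_{\osc}<2S(0)-2\gamma
$$
for some $\gamma>0$. The function $S$ is smooth, $0\leq S\leq S(0)$, and
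\begin{equation}\label{E:S}
S(\xi)>0\quad\Longrightarrow\quad\tfrac14\|\xi\|^2+\|\nabla S(\xi)\|^2\leq R_1^2.
\end{equation}
For $j\geq1$, put
$$
\ell_j:=2^{-j-1}(R-R_1),\qquad\eta_j:=\frac{\gamma\,\ell_j\,8^{-j}}{4S(0)}.
$$

Weak continuity implies that $\Pi\Phi(z)-\Pi\Phi(P_nz)\to0$ uniformly for $\|z\|\leq2A$. Indeed, if $z_n\rightharpoonup z$, then also $P_nz_n\rightharpoonup z$. So we may choose $n_1<n_2<\cdots$ with
\begin{equation}\label{E:modulus}
|h_N(t,x)-h_N(t,P_{n_j}x)|\leq\eta_j\quad\text{for all }N,\ t,\text{ and }x\in V_N.
\end{equation}
Finally, put $Q_j:=1-P_{n_j}$ and $C_0:=\frac12+R+\sup_sk(s)/s$. The set
$$
K:=\{z\in B:\ \|Q_jz\|\leq C_02^{-j}\text{ for all }j\geq1\}
$$
is compact in norm.

\subsection{Approximate trajectories starting from a compact set}
It is important that $K$ does not depend on the parameter $J_0$ in the next statement.

\begin{prop}[Compact witnesses]\label{P:witness}
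Let $J\geq J_0\geq1$, $N=n_J$, and $\beta=2\sum_{j\geq J_0}\ell_j$. There exist $z\in K$, $x,y\in C^1([0,1];V_N)$, and $w\in C([0,1];V_N)$ such that
\begin{equation}\label{E:witness}
y(t)=\int_0^ti\nabla h_N(s,x(s))\,ds,\qquad x(t)=z+y(t)-\int_t^1w(s)\,ds,\qquad x(1)\in B,
\end{equation}
and, for all $j\geq J_0$,
\begin{equation}\label{E:tails}
\|w\|_{L^2_t}\leq\beta,\qquad\|Q_jy\|_{L^2_t}\leq2^{-j},\qquad\|Q_jw\|_{L^2_t}\leq\beta2^{-j}.
\end{equation}
\end{prop}

\begin{proof}
Step 1: A discrete action. Let $M$ be a large integer. We work on the space $E=V_N^M\times V_N^M$ of pairs $(\bx,\bxi)=(x_1,\dots,x_M,\xi_1,\dots,\xi_M)$, and write $y_m=\xi_1+\dots+\xi_m$, with $y_0=0$. Define
\begin{gather*}
q:=\sum_m(x_m,i\xi_m),\qquad a(\bx):=\frac1M\sum_mh_N(\tfrac mM,x_m),\\
\Theta_j(\bxi):=\|Q_jy_M\|^2+\mathbf 1_{j\geq J_0}\frac1M\sum_m\|Q_jy_m\|^2.
\end{gather*}
For $\eps$ in the box $\mathcal I=[-1,1]\times\prod_{j=1}^J[0,\ell_j]$, put
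$$
b_\eps(\bxi):=\frac12\sum_{m<m'}(i\xi_m,\xi_{m'})+\eps_0S(y_M)+\sum_{j=1}^J\eps_j\Theta_j(\bxi).
$$
Let $\zeta(\bxi)$ be a smooth compactly supported function equal to $1$ near the ball $\{|\bxi|\leq\sup|\nabla a|\}$. The form $q$ is nondegenerate and $a+\zeta b_\eps\in\mathcal G$.

Differentiating in $\bx$ shows that every critical point of $q+a+\zeta b_\eps$ obeys $\bxi=i\nabla a(\bx)$, that is,
\begin{equation}\label{E:crit1}
\xi_m=\tfrac iM\nabla h_N(\tfrac mM,x_m).
\end{equation}
In particular, $\zeta=1$ near such a point. Differentiating in $\xi_m$ then gives $x_m=-i\nabla_{\xi_m}b_\eps$. Explicitly,
\begin{equation}\label{E:crit2}
x_m=z+\tfrac12(y_{m-1}+y_m)-\frac{2i}M\sum_{m'\geq m}\Lambda y_{m'},\qquad z:=-\tfrac12y_M-i\Gamma y_M,
\end{equation}
where
$$
\Lambda:=\sum_{j=J_0}^J\eps_jQ_j,\qquad\Gamma:=-\eps_0\frac{k(\|y_M\|)}{\|y_M\|}+2\sum_{j=1}^J\eps_jQ_j.
$$
The quotient is read as zero if $y_M=0$.

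Step 2: Averaging over $\eps$. By Lemma~\ref{L:minimax}(a), the function $C(\eps):=c(a+\zeta b_\eps)$ is Lipschitz. We estimate its increment across $\mathcal I$ in each coordinate direction, with the other coordinates held fixed.

If $a$ is replaced by $0$, then all critical points have $\bxi=0$. By Lemma~\ref{L:minimax}(c), $c(\zeta b_\eps)$ therefore increases by exactly $2S(0)$ as $\eps_0$ goes from $-1$ to $1$. For large $M$ we have $\osc a\leq2S(0)-2\gamma$. So by Lemma~\ref{L:minimax}(a), $C$ increases by at least $2\gamma$.

Next let $1\leq j\leq J$, and replace $a$ by $a_j(\bx):=a(P_{n_j}x_1,\dots,P_{n_j}x_M)$. All critical points now obey $\bxi=i\nabla a_j$, so that $Q_j\xi_m=0$ for every $m$ and $\Theta_j=0$. By Lemma~\ref{L:minimax}(c), $c(a_j+\zeta b_\eps)$ is independent of $\eps_j$. By \eqref{E:modulus}, $|a-a_j|\leq\eta_j$. Hence $C$ changes by at most $2\eta_j$ as $\eps_j$ varies.

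It follows that the mean value over $\mathcal I$ of
$$
\partial_{\eps_0}C-S(0)\sum_{j=1}^J4^j\partial_{\eps_j}C
$$
is at least $\gamma-S(0)\sum_j4^j\cdot2\eta_j/\ell_j\geq\gamma/2$. By Rademacher's theorem, there is an interior point $\eps$ at which $C$ is differentiable and this directional derivative is at least $\gamma/4$. Lemma~\ref{L:minimax}(b) then provides a critical point of $q+a+\zeta b_\eps$ at which
$$
S(y_M)-S(0)\sum_{j=1}^J4^j\Theta_j>0.
$$
As $S\leq S(0)$ and $\Theta_j\geq0$, we conclude that
\begin{equation}\label{E:selected}
S(y_M)>0\qquad\text{and}\qquad\Theta_j\leq4^{-j}\quad\text{for all }j\geq1.
\end{equation}
For $j>J$ the last bound is trivial, because $Q_j$ vanishes on $V_N$.

Step 3: The endpoints. The gradient $\nabla S(y_M)$ is a real multiple of $y_M$, so $i\nabla S(y_M)$ is orthogonal to $y_M$. Thus \eqref{E:S} and \eqref{E:selected} give
$$
\|\pm\tfrac12y_M-i\Gamma y_M\|\leq\|\pm\tfrac12y_M-i\eps_0\nabla S(y_M)\|+2\sum_j\ell_j\leq R.
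$$
Hence both $z$ and $z+y_M$ lie in $B$. Since $\Gamma$ commutes with $Q_j$, we also have $\|Q_jz\|\leq C_0\|Q_jy_M\|\leq C_02^{-j}$. Thus $z\in K$.

Step 4: The limit $M\to\infty$. Here $N$ is fixed. By \eqref{E:crit1} and \eqref{E:crit2}, the polygonal paths through $(m/M,x_m)$ and $(m/M,y_m)$ are bounded and Lipschitz, uniformly in $M$. Along a subsequence they converge uniformly to paths $x$ and $y$, while $z$ and $\eps$ also converge. In the limit we obtain \eqref{E:witness} with $w=2i\Lambda y$. The bound on $Q_jy$ in \eqref{E:tails} follows from \eqref{E:selected}. It implies the other two bounds, since
$$
\|w\|_{L^2_t}\leq2\sum_{j\geq J_0}\ell_j\|Q_jy\|_{L^2_t}\qquad\text{and}\qquad\|Q_jw\|_{L^2_t}\leq\beta\|Q_jy\|_{L^2_t}.\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:5}

Suppose that \eqref{E:energy} fails. Then $G$ in Section~\ref{S:4} can be chosen to displace $\Pi\Phi(B)$, and so $\varphi_1(B)\cap B=\emptyset$.

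By \eqref{E:A} and compactness of $[0,1]\times K$, there are $\delta>0$ and $L\geq1$ with the following property. Whenever $\dist(p,K)\leq\delta$ and $0\leq t\leq1$, we have $\varphi_1(p)\notin B$, and the point $x=\varphi_t(p)$ obeys
\begin{equation}\label{E:nbhd}
\|x\|<A,\qquad\|\nabla h(t,x)\|\leq L,\qquad\|D\varphi_t^{-1}(x)\|\leq L.
\end{equation}
Now fix $J_0$ so large that $(1+L)\beta<\delta$. For each $J\geq J_0$, let $z_J,x_J,y_J,w_J$ be given by Proposition~\ref{P:witness}, and put
$$
p_J(t):=\varphi_t^{-1}(x_J(t)).
$$
We have $\|p_J(0)-z_J\|\leq\beta<\delta$. On the other hand, $\varphi_1(p_J(1))\in B$, so $\dist(p_J(1),K)>\delta$. Let $\tau_J$ be the first time at which $\dist(p_J(t),K)=\delta$. Then \eqref{E:nbhd} holds for $x=x_J(t)$ when $0\leq t\leq\tau_J$.

We claim that the set
$$
\mathcal X:=\{x_J(t):\ J\geq J_0,\ 0\leq t\leq\tau_J\}
$$
is precompact in norm. By \eqref{E:galerkin} and \eqref{E:nbhd}, $y_J$ is $L$-Lipschitz on $[0,\tau_J]$, and $y_J(0)=0$. So if $\|Q_jy_J(t)\|=\mu$ for some $t\leq\tau_J$, then $\|Q_jy_J\|\geq\mu/2$ on an interval of length $\mu/(2L)$. For $j\geq J_0$, \eqref{E:tails} then forces $\mu^3\leq8L4^{-j}$. Therefore
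$$
\sup_{x\in\mathcal X}\|Q_jx\|\leq C_02^{-j}+(8L4^{-j})^{1/3}+\beta2^{-j}\longrightarrow0\quad\text{as }j\to\infty.
$$
As $\mathcal X$ is bounded, the claim follows. By continuity, $\nabla h([0,1]\times\mathcal X)$ is also precompact, and so
$$
\kappa_J:=\sup\{\|Q_J\nabla h(t,x)\|:\ 0\leq t\leq1,\ x\in\mathcal X\}\longrightarrow0\quad\text{as }J\to\infty.
$$

On $[0,\tau_J]$, \eqref{E:witness} and \eqref{E:galerkin} give $\dot x_J=i(1-Q_J)\nabla h(t,x_J)+w_J$. As $\varphi_t$ is the flow of $i\nabla h$,
$$
\dot p_J=D\varphi_t^{-1}(x_J)\bigl[w_J-iQ_J\nabla h(t,x_J)\bigr].
$$
Integrating, we obtain
$$
\delta\leq\|p_J(\tau_J)-z_J\|\leq\beta+L\beta+L\kappa_J.
$$
For large $J$, this contradicts the choice of $J_0$. This proves \eqref{E:energy}, and with it \eqref{E:cyl} and Theorem~\ref{T:nls}.\qed

\section{Proof of Theorem \ref{T:counter}}\label{S:6}

Enlarging the range of $\Pi$, we may assume that it has infinite dimension and infinite codimension. Let $\KK$ be a separable infinite-dimensional complex Hilbert space, let $\N_0=\{0,1,\dots\}$, and identify
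$$
\Pi\HH=\ell^2(\N_0;\KK),\qquad(1-\Pi)\HH=\KK\oplus\ell^2(\N_0;\C).
$$
We write points of $\HH$ as $(z,u,y)$ accordingly. The components $z_k\in\KK$ are the rooms, $u$ is the output, and $y$ will record the result of a measurement.

\subsection{Selecting the rooms}

\begin{lem}\label{L:select}
Let $\theta_0=0.99^{1/4}$. There is a smooth map
$$
v:\{z\in\ell^2(\N_0;\KK):\|z\|^2<1.02\}\to\ell^2(\N_0;\R)
$$
with all derivatives bounded, which depends only on the masses $a_k=\|z_k\|^2$, has $\|v\|=1$ and $v_k\geq0$, and obeys
\begin{equation}\label{E:gain}
\sum_kv_k(z)\|z_k\|\leq\theta_0\quad\text{whenever }\|z\|\leq1.
\end{equation}
\end{lem}

\begin{proof}
Put $a_{-1}=0$, $m_k=a_{k-1}+a_k+a_{k+1}$, and $Z=\sum_ka_km_k$. Then $Z$ is a continuous quartic polynomial in $z$. Let $j$ maximize $m_j$, so that $Z\leq\|z\|^2m_j$, and let $W=\{j-1,j,j+1\}$. If $Z>0.96$, then $m_j>0.94$. In that case $a_k<0.08$ for all $k\notin W$, and $a_k>0.3$ for some $k\in W$.

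Fix a smooth $\phi:\R\to[0,1]$ equal to $0$ on $(-\infty,0.1]$ and to $1$ on $[0.3,\infty)$. On $\{Z>0.96\}$ define
$$
s(z):=\frac{\sum_kk\,\phi(a_k)}{\sum_k\phi(a_k)}
=j+\frac{\phi(a_{j+1})-\phi(a_{j-1})}{\phi(a_{j-1})+\phi(a_j)+\phi(a_{j+1})}\in[j-1,j+1].
$$
The second formula persists near each point with the same $j$, and its denominator is at least $1$. Hence all derivatives of $s$ of positive order are bounded.

Take a smooth $b\geq0$ supported in $[-1,1]$ with $\sum_{k\in\Z}b(t-k)=1$. With $e_k$ the standard basis vectors, define the ray
$$
g(t):=\sum_{k\in\Z}b(t-k)\,e_{\max(k,0)}.
$$
All its derivatives are bounded, and $g(t)$ is supported on at most two adjacent indices. Take smooth functions $\mu,\nu:\R\to[0,1]$ such that $\mu=0$ below $0.97$ and $\mu=1$ above $0.98$, while $\nu=0$ below $0.98$ and $\nu=1$ above $0.99$. Set
$$
\tilde v:=(1-\mu(Z))\,e_0+\mu(Z)\,g\bigl(s-3+6\nu(Z)\bigr),\qquad v:=\tilde v/\|\tilde v\|,
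$$
with $\tilde v=e_0$ when $Z<0.97$. The entries of $\tilde v$ are nonnegative and sum to $1$, and at most three are nonzero. Thus $\|\tilde v\|\geq3^{-1/2}$, and $v$ is smooth with all derivatives bounded.

Suppose that \eqref{E:gain} fails for some $z$ with $\|z\|\leq1$. By Cauchy--Schwarz, the mass of $z$ on the support of $v$ exceeds $\theta_0^2>0.99$. If $Z\geq0.97$, then $m_j\geq0.97$, and so the support of $v$ must meet $W$. We show that this is impossible.

Assume first that $v$ is supported in $\{k,k+1\}$ for some $k$. Then $Z\geq(a_k+a_{k+1})^2>\theta_0^4=0.99$, so $\tilde v=g(s+3)$. This is supported on indices greater than $s+2\geq j+1$, and so misses $W$.

Otherwise $0<\mu(Z)<1$. Then $0.97<Z<0.98$, and $\tilde v$ is a combination of $e_0$ and $g(s-3)$. Moreover $s>4$, since otherwise $v$ would be supported in $\{0,1\}$. Thus every index in the support of $v$ is less than $s-2\leq j-1$. Again $v$ misses $W$.
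\end{proof}

\subsection{Measurement and exchange}
Call a Hamiltonian on $\HH$ \emph{tame} if it is smooth, all its derivatives are bounded on bounded sets, and the trajectories from any bounded set exist and remain in a bounded set for $|t|\leq1$. Call a map \emph{admissible} if it is a finite composition of time-one maps of tame Hamiltonians. Every unitary operator is admissible, since it has the form $e^{iA}$ with $A$ bounded and self-adjoint. Conjugation by a dilation preserves admissibility.

\begin{lem}\label{L:step}
Fix $\theta\in(\theta_0,1)$. For every $M>0$ there is an admissible map $\Psi$ such that $\|\Pi\Psi(z,u,y)\|\leq\theta$ whenever $\|z\|\leq1$ and $\|u\|,\|y\|\leq M$.
\end{lem}

\begin{proof}
Let $T$ be large, and let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[1.01,\infty)$. We first follow, for unit time, the flow of
$$
H_1:=-T\chi(\|z\|^2)\sum_kv_k(z)\Im y_k.
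$$
This Hamiltonian is invariant under a phase rotation of any single $z_k$. Hence every $\|z_k\|$ is conserved, and so is $v=v(z)$. Moreover, $\dot u=0$ and $\dot y=T\chi(\|z\|^2)v$. Thus $H_1$ is tame. For the data under consideration, its time-one map replaces $y$ by $y+Tv$ and leaves $u$ and all the $\|z_k\|$ unchanged.

Next we follow, for unit time, the flow of
$$
H_2:=\kappa\Bigl(iu,\sum_ky_kz_k\Bigr),\qquad\kappa:=\frac\pi{2T}.
$$
Hamilton's equations give
\begin{equation}\label{E:swap}
\dot u=\kappa\sum_ky_kz_k,\qquad\dot z_k=-\kappa\bar y_ku,\qquad\|\dot y\|\leq\kappa\|u\|\|z\|.
\end{equation}
The first two equations conserve $\|u\|^2+\|z\|^2$, so $H_2$ is tame. For our data,
$$
\|y(t)-Tv\|\leq M+\kappa(M^2+1)\quad\text{for }0\leq t\leq1,
$$
and hence $\kappa y(t)=\frac\pi2v+O_M(T^{-1})$ in $\ell^2$. By Duhamel's formula, $(u,z)$ stays within $O_M(T^{-1})$ of the solution of the norm-preserving linear system obtained by replacing $\kappa y$ with $\frac\pi2v$ in \eqref{E:swap}. For that system, $\ddot u=-(\pi/2)^2u$, because $\|v\|=1$. Its solution therefore obeys $u(1)=\sum_kv_kz_k(0)$. By \eqref{E:gain}, the true solution obeys
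$$
\|u(1)\|\leq\theta_0+O_M(T^{-1})\leq\theta,
$$
provided $T$ is large enough. Finally, we apply a unitary operator that carries the $u$-subspace onto $\Pi\HH$. One exists because both subspaces have infinite dimension and infinite codimension.
\end{proof}

We can now prove Theorem~\ref{T:counter}. Suppose that an admissible map sends $\bar B(0,R)$ into $\{\|\Pi\,\cdot\|\leq\varrho\}$; the identity does so with $\varrho=R$. The image is bounded. So we may compose with a map from Lemma~\ref{L:step}, conjugated by the dilation by $\varrho$, to replace $\varrho$ by $\theta\varrho$. As $\theta$ does not depend on $M$, finitely many steps yield an admissible map that sends $\bar B(0,R)$ into $\{\|\Pi\,\cdot\|<r\}$.

This map is built from finitely many Hamiltonians, and all trajectories that arise from $\bar B(0,R)$ stay in a bounded set. Multiply each Hamiltonian by a smooth radial cutoff, of bounded support, that equals $1$ near this set. The resulting symplectomorphism $\Phi$ is unchanged on $\bar B(0,R)$ and is the identity outside a bounded set. The vector fields now have all derivatives bounded. By Gronwall's inequality, so do $\Phi$ and $\Phi^{-1}$.\qed

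\end{document}
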